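\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[Monge-Amp\`ere flows in K\"ahler families]{Complex Monge-Amp\`ere flows in K\"ahler families and invariance of plurigenera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
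We study complex Monge-Amp\`ere flows along the fibres of a smooth proper family with K\"ahler total space. We prove that their weak solutions vary plurisubharmonically, even after the first singular time, and that a pseudoeffective adjoint class contains a positive current with minimal singularities on every fibre. It follows that the plurigenera are constant in such a family, as conjectured by Siu.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\pi:\X\to\Delta$ be a proper holomorphic submersion onto the unit disc, with connected fibres $X_y$ of dimension $n\geq1$, and let $\omega$ be a K\"ahler form on $\X$. Write $\Omega$ for the volume form $\omega^n$ of the fibres, and $\kappa$ for the curvature of the metric it induces on $K_{\X/\Delta}$. Fix a smooth closed $(1,1)$-form $\beta\geq0$ on $\X$, for instance $\beta=0$, and set $\gamma=\kappa+\beta$ and $\theta_t=\omega+t\gamma$. On each fibre we consider the flow
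\[
(CMAF)\hskip1cm \frac{\partial\f_t}{\partial t}=\log\frac{(\theta_t+dd^c\f_t)^n}{\Omega},\qquad \f_0=0,
\]
which is the potential form of the twisted K\"ahler-Ricci flow $\partial_t\omega_t=-Ric(\omega_t)+\beta$. We want to know how its solution depends on the fibre, also after it has become singular, and what this says about the canonical bundle.

\medskip
On a single manifold such flows are well understood. Their smoothing effect on rough data was established by Song-Tian \cite{ST17}, Guedj-Zeriahi \cite{GZ17} and Di Nezza-Lu \cite{DNL17}, and for general right hand sides by T\^o \cite{To17,To18}. Weak solutions continue to exist while the class $\{\theta_t\}$ is big \cite{To21}. In a family, Berman \cite{Ber13} showed that relative K\"ahler-Ricci flows preserve positivity on the total space while they are smooth; elliptic versions are due to Schumacher \cite{Sch12} and P\u aun \cite{Pau17}, and to Tsuji \cite{Tsu09} in the projective case. Past a singular time the potentials have poles, and the difficulty is that these poles could jump on a special fibre.

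\medskip
This is also the difficulty in the invariance of plurigenera. Siu \cite{Siu98,Siu02} proved the invariance for projective families and conjectured it in the K\"ahler case. His proof and P\u aun's \cite{Pau07} add $K_\X$ to an ample line bundle, one copy at a time. The flow is a continuous version of this induction which needs no ample bundle. Partial results on the conjecture are due to Levine \cite{Lev83} and Cao-P\u aun \cite{CP20}, and Demailly \cite{Dem22} proposed an approach through Bergman bundles. Volumes of adjoint classes were studied by Hacon-Li-Rao \cite{HLR26} when the central fibre is projective.

\medskip
The central result of this paper reads as follows.

\medskip
\textbf{Theorem A.} \textit{Assume that the class of $\gamma=\kappa+\beta$ is pseudoeffective on $X_0$. Then there is a $\gamma$-psh function on $\X$ whose restriction to every fibre is $\gamma$-psh with minimal singularities. Moreover the volume of $\{\gamma\}|_{X_y}$ does not depend on $y$.}

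\medskip
It settles Siu's conjecture for families with K\"ahler total space, in a twisted form.

\medskip
\textbf{Theorem B.} \textit{Let $L$ be a line bundle on $\X$ with a smooth metric of semipositive curvature, for instance the trivial bundle, and let $m\geq1$. Every section of $mK_{X_0}+L$ extends to $\X$, and $h^0(X_y,mK_{X_y}+L)$ does not depend on $y$.}

\medskip
The method also shows that positivity survives the singularities of the flow.

\medskip
\textbf{Theorem C.} \textit{Assume that $\{\theta_T\}$ is big on $X_0$. For each $t\in(0,T]$ there is a $\theta_t$-psh function on $\X$ which agrees, almost everywhere on each fibre, with the weak solution of $(CMAF)$ on that fibre at time $t$.}

\medskip
Two comments on the scope are in order.
\begin{itemize}
\item The K\"ahler form on the total space is used throughout. We do not treat the version of Siu's conjecture in which only the fibres are K\"ahler.
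\item The case $L=\mathcal O$ of Theorem B can also be approached through the minimal model program and abundance, following Nakayama \cite{Nak87}, and that subject is moving quickly. Our proof uses neither, and it covers adjoint classes which are transcendental or not abundant.
\end{itemize}

Section \ref{s:prelim} collects the tools and outlines the argument. Section \ref{s:apriori} proves an a priori estimate for the flow, by a maximum principle on a space of holomorphic discs. Section \ref{s:poles} uses it to show that no additional poles appear on a fibre. Theorems A and B are proved in Section \ref{s:proof}, and Theorem C in Section \ref{s:flow}.

\section{Preliminaries and Strategy}\label{s:prelim}

We put $dd^c=i\partial\bar\partial$ and $\X_r=\pi^{-1}\{|y|<r\}$. The constant $C$ may change from line to line.

\subsection{Quasi-plurisubharmonic functions and volumes}
Let $\alpha$ be a smooth closed real $(1,1)$-form on a K\"ahler manifold $(Y,\omega)$. An $\alpha$-psh function has {\sl analytic singularities} if it is smooth off its polar set and is locally of the form $c\log\sum|f_j|^2+O(1)$, with $f_j$ holomorphic and $c>0$ fixed. Its exponential is then continuous.

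\begin{thm}[{\cite[Proposition 3.7]{Dem92}, \cite[Theorem 3.2]{DP04}}]\label{t:dem}
If $\alpha+dd^c\Phi\geq\e\omega$ with $\e>0$, then on any relatively compact open subset of $Y$ there is $\Phi'\geq\Phi$ with analytic singularities and $\alpha+dd^c\Phi'\geq\e\omega/2$.
\end{thm}

The references take $Y$ compact. The construction glues finitely many local approximants, and applies unchanged on relatively compact sets.

Now let $Y$ be compact of dimension $n$, and let $V_\alpha$ be the largest nonpositive $\alpha$-psh function. An $\alpha$-psh function $\psi$ has {\sl minimal singularities} if $\psi\geq V_\alpha-C$. Its {\sl mass} $m(\psi)$ is the total mass of the non-pluripolar product $(\alpha+dd^c\psi)^n$. We set $\vol(Y,\alpha)=m(V_\alpha)$ if $\{\alpha\}$ is big, and $\vol(Y,\alpha)=0$ otherwise.

\begin{thm}\label{t:vol}\leavevmode
\begin{enumerate}
\item The volume is continuous on $H^{1,1}(Y,\mathbb R)$, and positive on big classes \cite{Bou02}.
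\item If $\psi,\psi',\chi$ are $\alpha$-psh and $\psi'\geq(1-\delta)\psi+\delta\chi-C$ with $0\leq\delta<1$, then $m(\psi')\geq(1-\delta)^nm(\psi)$ \cite{BEGZ10,WN19}.
\item Let $\alpha\leq C_0\omega$ be big. If $m(\psi)=\vol(Y,\alpha)$ and $(\alpha+dd^c\psi)^n\leq C_0\vol(Y,\alpha)\,\omega^n$, then $\psi-\sup\psi\geq V_\alpha-C$, where $C$ depends only on $(Y,\omega)$ and $C_0$ \cite[Theorems 3.1 and 4.1]{BEGZ10}, \cite[Theorem 1.9]{DGG23}.
\end{enumerate}
\end{thm}

By the formulas of Green and Jensen, all $C_0\omega$-psh functions satisfy
\begin{equation}\label{e:sup}
\Big|\sup_Y\psi-\log\int_Ye^\psi\omega^n\Big|\leq C,
\end{equation}
and $C$ is locally uniform when $Y$ moves in a smooth family.

\subsection{Subsolutions and supersolutions}
In this subsection and in Section \ref{s:apriori}, the base of the family is an open subset of $\C^d$, the form $\gamma$ is any smooth closed real $(1,1)$-form, and $\theta_t=\omega+t\gamma$. We write $T_\pi=\ker d\pi$. Given a function $h$, we consider on the fibres the flow and the stationary equation
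\begin{align}
\partial_t\f&=\log\frac{(\theta_t+dd^c\f)^n}{\Omega}+h,\qquad\f_0=0,\label{e:flow}\\
(\gamma+dd^c\phi)^n&=e^{\phi-h}\,\Omega.\label{e:stat}
\end{align}

\begin{defi}\label{d:sub}
An upper semicontinuous $u:[0,T]\times X_b\to[-\infty,\infty)$ with $u_0\leq0$ is a {\sl subsolution} of \eqref{e:flow} if the following holds. Whenever $t_0>0$ and a smooth $q$ satisfies $q\geq u$ near $(t_0,x_0)$ for $t\leq t_0$, with equality at $(t_0,x_0)$, we have at that point
\[
\theta_t+dd^cq\geq0,\qquad(\theta_t+dd^cq)^n\geq e^{\partial_tq-h}\,\Omega.
\]
A smooth $v$ on $[0,T]\times\X$ with $v_0\geq0$ is a {\sl supersolution} if there is a smooth family of hermitian metrics $g_t$ on $T_\pi$ such that
\[
\partial_tv\geq\tr_{g}(\theta_t+dd^cv)-n+\log\frac{g^n}{\Omega}+h .
\]
For \eqref{e:stat} we drop the time variable and replace $\theta_t,\partial_tq,\partial_tv$ by $\gamma,q,v$.
\end{defi}

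These are viscosity notions, as in \cite{EGZ16}. The {\sl weak solution} of $(CMAF)$ on a fibre is the upper envelope of all subsolutions. We shall use four elementary facts.

\begin{enumerate}
\item[(S1)] Let $v$ be a smooth solution, on all fibres, of the equation in which $\gamma$ is replaced by a larger smooth form, closed or not. Then $v$ is a supersolution, with $g$ the positive form appearing in that equation. By the maximum principle it dominates every subsolution.
\item[(S2)] If $u$ is quasi-psh and $\gamma+dd^cu\geq c\omega$ with $c>0$, then $u-C$ is a subsolution of \eqref{e:stat} with $h=0$, for $C$ large.
\item[(S3)] A convex combination of two subsolutions is a subsolution wherever one of them is smooth, because $\log\det$ is concave.
\item[(S4)] On an open set, a decreasing limit of smooth solutions is a subsolution.
\end{enumerate}

\subsection{Holomorphic discs}
Let $f:\D\to Y$ be holomorphic, with relatively compact image and finite area $A(f)=\int_\D f^*\omega$. It is of class $W^{1,2}$, so it has a trace on the circle. Let $\sigma$ be the rotation invariant probability measure on the circle, and let $dm$ be Lebesgue measure on $\D$. Set $f^r(z)=f(rz)$ and
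\[
\langle f,\alpha\rangle=\frac1\pi\int_\D\log\frac1{|z|}\,f^*\alpha .
\]
Jensen's formula gives $\Phi(f(0))\leq\langle f^r,\alpha\rangle+\int\Phi\circ f^r\,d\sigma$ for $\alpha$-psh $\Phi$ and $r<1$. For continuous $v$, let $P_\alpha(v)$ be the largest $\alpha$-psh function below $v$, or $-\infty$ if there is none. We need Magn\'usson's extension of Poletsky's theorem.

\begin{thm}[\cite{Mag12}]\label{t:pol}
Let $Y$ be a connected complex manifold, and let $\alpha$ be a difference of two K\"ahler forms. Then
\[
P_\alpha(v)(x)=\inf\Big\{\langle f,\alpha\rangle+\int v\circ f\,d\sigma\Big\},
\]
the infimum being over all $f$ holomorphic near $\overline\D$ with $f(0)=x$.
\end{thm}

The next statements are standard; see \cite[Chapter 4]{MS12}. The second one is Lelong's monotonicity of area.

\begin{lem}\label{l:hbar}
For a compact $K\subset Y$ there are $\hbar,C>0$ with the following properties.
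\begin{enumerate}
\item If $f:D(z,r)\to K$ is holomorphic of area $a<\hbar$, then $|f'(z)|^2\leq Ca/r^2$.
\item Each $x\in K$ is the centre of a chart $\tau$ with range $\{|\tau|<3\}$, such that every holomorphic disc in $K$ which has boundary in $\{|\tau|\leq1\}$ and leaves the chart has area at least $\hbar$.
\item A sequence $f_k:\D\to K$ of bounded area has a subsequence converging smoothly to a holomorphic $f:\D\to K$ outside a finite set $\Sigma$. At each point of $\Sigma$ the limit of the measures $f_k^*\omega$ has an atom of mass at least $\hbar$.
\end{enumerate}
\end{lem}

\subsection{Strategy of the proof}
Call a function on a fibre {\sl extendable} if it lies below the restriction of a $\gamma$-psh function defined near that fibre. The argument has four steps.

\begin{itemize}
\item We show that an extendable subsolution lies below $P_\gamma(v)$, for any supersolution $v$ on the whole family. This plays the role of an Ohsawa-Takegoshi estimate. By Theorem \ref{t:pol} it is an inequality for discs. We take a disc which violates it most, deform this disc along a frame which is unitary on the boundary, and find that the canonical bundle cancels the Jacobian of the deformation.
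\item We show that a strictly positive extendable potential can be replaced by an extendable one with smaller poles. For this we apply the first step to a twist $h$ with a moving logarithmic pole.
\item We deduce that the solutions of \eqref{e:stat} for $\gamma+\e\omega$ glue to a psh function on $\X$ and have constant volume. A continuity argument then reaches every $\e>0$.
\item We let $\e\to0$, using Theorem \ref{t:vol}(3).
\end{itemize}

Several ingredients have precedents. Frames which are unitary on the boundary come from Wiener-Masani factorization, as in Coifman-Semmes \cite{CS93}. Deformations of discs were used by Du-Xie \cite{DX26} to construct rational curves. Holomorphic curves and positivity of the canonical bundle also meet in the recent proof of Kobayashi's ampleness conjecture \cite{OAI26,Iwa26}; there rational curves are excluded by hypothesis, whereas we have to deal with bubbles. The moving pole is modelled on Angehrn-Siu \cite{AS95}, and the gluing in Section \ref{s:poles} is of the kind used in \cite{CGZ13}.

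\section{A priori estimates}\label{s:apriori}

Let $B\subset\C^d$ be a bounded convex domain and let $b\in B$. Let $\pi:\X\to B'$ be a family as above, over a neighbourhood $B'$ of $\overline B$. All envelopes are taken on $\pi^{-1}(B)$. Let $\hat h$ be smooth on $\X$, and let $h\leq\hat h$ be quasi-psh on $\pi^{-1}(B)$ with
\begin{equation}\label{e:twist}
\gamma-\kappa+dd^ch\geq0 .
\end{equation}

\begin{thm}\label{t:main}
Let $v$ be a supersolution of \eqref{e:flow} with twist $\hat h$, and let $u$ be a subsolution on $[0,T]\times X_b$ with twist $h$. Assume that $u_t\leq\Phi_t|_{X_b}$, where the $\Phi_t$ are $\theta_t$-psh and uniformly bounded above on a fixed neighbourhood of $X_b$. Then $u_t\leq P_{\theta_t}(v_t)$ on $X_b$ for all $t\in[0,T]$.
\end{thm}

Let $\cD$ be the set of holomorphic maps $f:\D\to\pi^{-1}(B)$ of finite area with $f(0)\in X_b$. We give it the topology of locally uniform convergence. By Theorem \ref{t:pol} it suffices to prove that
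\[
J_t(f):=\langle f,\theta_t\rangle+\int v_t\circ f\,d\sigma-u_t(f(0))\geq0\qquad\text{on }[0,T]\times\cD.
\]
This is clear for $t=0$. By Cauchy's estimates there is $\rho>0$ such that every $f\in\cD$ maps $\{|z|\leq\rho\}$ into the domain of the $\Phi_t$. Hence $u_t(f(0))\leq\langle f^\rho,\theta_t\rangle+C$, and therefore
\begin{equation}\label{e:lower}
J_t(f)\geq-C(1+A(f)).
\end{equation}
This is the only use of the functions $\Phi_t$.

\subsection{Deforming a disc}

\begin{lem}\label{l:def}
Let $f\in\cD$ be of class $W^{1,3}$, and let $g$ be a hermitian metric on $T_\pi$. There is a family $F_w\in\cD$, for $w$ near $0$ in $\C^n$, which is smooth as a map into $W^{1,3}$ and satisfies:
\begin{enumerate}
\item $F_0=f$, $\pi\circ F_w=\pi\circ f$, and $F_w(z)$ is holomorphic in $w$ for each $z\in\overline\D$;
\item the sections $\xi_i=\partial_{w_i}F_w|_{w=0}$ form a holomorphic frame of $f^*T_\pi$, which is $g$-orthonormal on $\partial\D$.
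\end{enumerate}
\end{lem}

\begin{proof}
In a trivialization of class $W^{1,3}$, the $\bar\partial$-operator of $f^*T_\pi$ has coefficients in $L^3$. Extending them by zero defines a holomorphic bundle on a larger disc, which is trivial. So $f^*T_\pi$ has a holomorphic frame of class $W^{1,3}$.

The traces of $W^{1,3}$ functions form a decomposing $R$-algebra on the circle. The Gram matrix of the frame therefore factors there as $S^*S$, with $S^{\pm1}$ holomorphic on $\D$ and of class $W^{1,3}$ \cite[Chapters II and V]{CG81}. Changing the frame by $S^{-1}$ gives the $\xi_i$.

Take fibre coordinates $\tau_a$ and a partition of unity $\chi_a$. For $x'$ near $x$ in the same fibre, the map
\[
x'\mapsto\sum_a\chi_a(x)(d_x\tau_a)^{-1}\big(\tau_a(x')-\tau_a(x)\big)\in T_{\pi,x}
\]
is a local biholomorphism. Let $\mathrm{ex}_x$ be its inverse. For small sections $\eta$ of $f^*T_\pi$, the map $\mathrm{ex}_f(\eta)$ is holomorphic if and only if $\bar\partial\eta+\mathcal Q(\eta)=0$. Here $\mathcal Q:W^{1,3}\to L^3$ is holomorphic and vanishes to second order at $0$. The Cauchy transform in the frame $\xi$ is a bounded right inverse of $\bar\partial$. The implicit function theorem now gives solutions $\eta_w=\sum w_i\xi_i+O(|w|^2)$, holomorphic in $w$. Set $F_w=\mathrm{ex}_f(\eta_w)$.
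\end{proof}

For such a family we write
\[
\Box=\sum_i\partial_{w_i}\partial_{\bar w_i}\big|_{w=0},\qquad H=\sum_i|\xi_i|^2_\omega,\qquad E=\int_\D H\,dm .
\]
The pull-back of $\omega$ by $(z,w)\mapsto F_w(z)$ is closed, so
\begin{equation}\label{e:boxomega}
\Box(F_w^*\omega)=dd^cH\qquad\text{on }\D.
\end{equation}
Similarly, let $\alpha$ be closed. Apply Jensen's formula on $\{|z|\leq r\}$ to a potential of its pull-back, and let $r\to1$. This gives
\begin{equation}\label{e:boxT}
\partial_{w_i}\partial_{\bar w_j}\langle F_w,\alpha\rangle\big|_{w=0}=\int\alpha(\xi_i,\bar\xi_j)\,d\sigma-\alpha(\xi_i,\bar\xi_j)(0),
\end{equation}
where we identify $(1,1)$-forms with hermitian forms.

\subsection{Bounding the variation of the area}
The frame may be very large inside the disc. The point of the next lemma is that the area does not feel this. Put $R(f)=\int_\D(1-|z|^2)f^*\omega$.

\begin{lem}\label{l:area}
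There is $C_1>0$, independent of $f$ and uniform over the metrics $g=g_t$, such that
\[
\Box\,(1+A(F_w))^2\leq C_1(1+A(f))^2,\qquad\Box R(F_w)\leq C_1-2E .
\]
\end{lem}

\begin{proof}
On the circle $H=\varrho\circ f$, where $\varrho=\tr_g\omega$ is smooth on $\X$. The second inequality follows from \eqref{e:boxomega} and Green's formula.

For the first, write $A=A(f)$. Let $G\geq0$ solve $dd^cG=-f^*\omega$ with zero boundary values. Since $f^*\omega\in L^{3/2}$, we have $G\in W^{1,6}_0\cap C^0(\overline\D)$. A holomorphic section $s$ of $f^*T_\pi$ or of its dual satisfies $dd^c\log|s|_g^2\geq-Cf^*\omega$, hence $|s|^2_g\leq e^{CG}\max_{\partial\D}|s|^2_g$. Apply this to the $\xi_i$, and to constant linear combinations of the dual frame. We get
\begin{equation}\label{e:H}
e^{-CG}\varrho\circ f\leq H\leq Ce^{CG}.
\end{equation}
Bochner's formula reads $H_{z\bar z}=|\nabla\xi|^2+O(H|f'|^2)$, where $\nabla$ is the Chern connection of $f^*T\X$. In particular $dd^cH$ is integrable.

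By \eqref{e:H}, the function $\ell=H-\varrho\circ f+C'G$ is nonnegative for $C'$ large, and it vanishes on the circle. Its circular means cannot increase near $r=1$, so $\int_\D dd^c\ell\leq0$. Therefore
\begin{equation}\label{e:boxA}
\Box A(F_w)=\int_\D dd^cH\leq\int_\D f^*dd^c\varrho+C'A\leq CA .
\end{equation}

It remains to bound the first derivatives. Let $\varpi=e^{-C''G}$, with $C''$ so large that $\varpi^2H\leq Ce^{-G}$. Integration by parts gives
\[
\int\varpi^2H|\nabla G|^2dm\leq C\int e^{-G}|\nabla G|^2dm\leq C\int(1-e^{-G})f^*\omega\leq CA .
\]
Write $\varpi^2dd^cH=dd^cH-(1-\varpi^2)dd^cH$. Integrate the last term by parts, noting that $1-\varpi^2$ vanishes on the circle. By \eqref{e:boxA} and Bochner's formula,
\[
\int\varpi^2|\nabla\xi|^2dm\leq CA+C\int\varpi^2\sqrt H\,|\nabla G|\,|\nabla\xi|\,dm ,
\]
so the left hand side is at most $CA$.

Finally $\partial_{w_i}A(F_w)|_{w=0}=\int_\D d\eta_i$, where $\eta_i$ is the pull-back by $f$ of the contraction of $\omega$ with $\xi_i$. We have $|\eta_i|\leq C\sqrt H|f'|$ and $|d\eta_i|\leq C|\nabla\xi||f'|$. Since $\int d\eta_i=\int d(\varpi\eta_i)$, the Cauchy-Schwarz inequality gives $|\partial_{w_i}A|\leq CA$. Together with \eqref{e:boxA}, this proves the lemma.
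\end{proof}

\subsection{Removing the bubbles}
From now on we suppose, for a contradiction, that $J_t(f)<0$ for some $(t,f)$. Fix $\e>0$ so small that
\[
\cP(t,f)=J_t(f)+\e e^{3C_1t}(1+A(f))^2+\e R(f)
\]
takes a negative value. By \eqref{e:lower}, $\cP$ is bounded below, and the area is bounded on $\{\cP<0\}$. A minimizing sequence may develop bubbles. We cannot discard them, since $\theta_t$ may have negative degree on them. Instead we perturb $\cP$.

\begin{defi}
A pair $(\cU,Q)$, with $\cU\subset\cD$ open and $Q:\cU\to[0,\infty)$ continuous, is {\sl admissible} if the following hold.
\begin{enumerate}
\item[(a)] The infimum $\mu$ of $\cP+Q$ on $[0,T]\times\cU$ is negative. There are $\eta>0$ and a closed subset $\cC$ of $\cD$, contained in $\cU$, such that $\cP(t,f)+Q(f)\leq\mu+\eta$ implies $f\in\cC$.
\item[(b)] For each $f\in\cU$ we have $Q(f^r)\leq Q(f)+O(1-r)$ as $r\to1$.
\item[(c)] There is $\e'<\e$ such that, for every family as in Lemma \ref{l:def} with $F_0\in\cU$, the function $Q(F_w)$ is smooth in $w$ and $\Box Q(F_w)\leq\e'E$.
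\end{enumerate}
\end{defi}

\begin{lem}\label{l:min}
For some admissible pair, $\cP+Q$ attains its infimum.
\end{lem}

\begin{proof}
The pair $(\cD,0)$ is admissible. Apply Lemma \ref{l:hbar} with $K=\pi^{-1}(\overline B)$. For any admissible pair, a subsequence of a minimizing sequence $(t_k,f_k)$ converges to some $(t,f)$ outside a finite set $\Sigma$. As $B$ is convex, $f\in\cD$. The areas of all these limits are uniformly bounded. Choose the pair and the sequence so that $A(f)$ is within $\hbar/2$ of the supremum of these areas. We claim that $\Sigma$ is empty.

Assume $p\in\Sigma$, and let $\tau$ be the chart centred at $f(p)$. Choose $s$ so small that $D=D(p,5s)\Subset\D$ and
\[
\overline D\cap\Sigma=\{p\},\qquad\int_Df^*\omega<\hbar/8,\qquad|\tau\circ f|<1/2\ \text{ on }\overline D.
\]
Let $\zeta\in C_c^\infty(D\setminus\{p\})$ take values in $[0,1]$ and equal $1$ on $\{s\leq|z-p|\leq4s\}$. Embed a neighbourhood of $K$ isometrically in a Euclidean space, and set
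\[
M_1(\tilde f)=\int\zeta\,\tilde f^*\omega,\qquad M_2(\tilde f)=\int_\D|\tilde f-f|^2dm .
\]
There is $\eta_1>0$ such that $M_2(\tilde f)<\eta_1$ implies:
\begin{enumerate}
\item[(i)] $\int_{\D\setminus D}\tilde f^*\omega\geq A(f)-\hbar/4$;
\item[(ii)] if also $M_1(\tilde f)<\hbar$, then $|\tau\circ\tilde f|<1$ on $\{2s\leq|z-p|\leq3s\}$.
\end{enumerate}
Indeed (i) is the lower semicontinuity of the energy under $L^2$ convergence, and (ii) follows from the gradient bound in Lemma \ref{l:hbar}(1). Put $M=M_1+\hbar M_2/\eta_1$. Then $M(f_k)\to M_1(f)<\hbar/8$.

On $\{M<\hbar\}$ consider the negative Fourier coefficients
\[
c(\tilde f)=\frac1{2\pi}\int_0^{2\pi}\tau_j\big(\tilde f(p+2se^{i\vartheta})\big)e^{il\vartheta}d\vartheta,\qquad l\geq1 .
\]
They satisfy $|c|\leq1$. If they all vanish at $f_k$, then $\tau\circ f_k$ extends holomorphically from the annulus to $D(p,3s)$. By the identity theorem, $f_k$ then maps this disc into $\{|\tau|<1\}$. As the area concentrates at $p$, this is impossible for $k$ large.

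By \eqref{e:boxomega} we have $\Box M\leq CE$. Fix $\delta>0$ with $\delta\hbar<\min(\eta,-\mu)$ and $\delta C<\e-\e'$. Next fix $k$ large, then a coefficient $c$ with $c(f_k)\neq0$, and then $\delta'>0$ small. We can arrange that
\[
Q'=Q+\delta M-\delta'\log|c|^2,\qquad\cU'=\cU\cap\{M<\hbar\}\cap\{c\neq0\}
\]
satisfy $\cP(t_k,f_k)+Q'(f_k)<\mu+\delta\hbar/4$.

The pair $(\cU',Q')$ is admissible. Its infimum $\mu'$ is negative. The two added terms are nonnegative, so $\cP+Q'\leq\mu'+\delta\hbar/4$ forces the disc into the closed set
\[
\cC'=\cC\cap\{M\leq\hbar/2\}\cap\{-\delta'\log|c|^2\leq\delta\hbar/2\}\subset\cU' .
\]
This gives (a). Property (b) is immediate for $M_1$ and $c$. For $M_2$ it follows from $\int|\tilde f^r-\tilde f|\,dm=O(1-r)$. Property (c) holds because $c(F_w)$ is holomorphic in $w$.

Let $f^\sharp$ be a limit of a minimizing sequence for $(\cU',Q')$. Along this sequence $M\leq\hbar/2$, so there is no concentration on $\{s<|z-p|<4s\}$. Thus $f^\sharp$ maps the circle $\{|z-p|=2s\}$ into $\{|\tau|\leq1\}$, with a nonzero negative Fourier coefficient. Hence $f^\sharp$ leaves the chart inside this circle, and has area at least $\hbar$ there. Also $M_2(f^\sharp)<\eta_1$. By (i) we get $A(f^\sharp)\geq A(f)+3\hbar/4$, contradicting the choice of $f$. The claim is proved.

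So $f_k\to f$ locally uniformly, and $f\in\cC\subset\cU$. The areas are bounded and the weights $\log\frac1{|z|}$ and $1-|z|^2$ vanish on the circle, so $\langle f_k,\theta_{t_k}\rangle$ and $R(f_k)$ converge to the corresponding values at $(t,f)$. The traces converge in $L^2$, by compactness of the trace operator. Finally $A$ and $-u$ are lower semicontinuous and $Q$ is continuous. Hence $(t,f)$ is a minimizer.
\end{proof}

\subsection{Regularity of the minimizer}
Let $(t_0,f)$ be the minimizer, and let $\mu<0$ be the minimum. Since $J_0\geq0$, we have $t_0>0$.

\begin{lem}
The disc $f$ is of class $W^{1,3}$.
\end{lem}

\begin{proof}
We compare $f$ with $f^r$ for $r$ near $1$. Put $a(r)=A(f)-A(f^r)$. The term involving the area decreases by at least $\e a(r)$, and $R$ does not increase. The terms $\langle f,\theta_{t_0}\rangle$ and $Q$ increase by at most $C(1-r)$. The boundary integral changes by at most
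\[
C\int_{r<|z|<1}|f'|\,dm\leq C\sqrt{(1-r)a(r)} .
\]
By minimality $\e a(r)\leq C(1-r)+C\sqrt{(1-r)a(r)}$, so $a(r)\leq C(1-r)$. Lemma \ref{l:hbar}(1) now gives $|f'(z)|^2\leq C/(1-|z|)$. Summing over dyadic annuli, $\int|f'|^3dm\leq C\sum2^{j/2}2^{-j}<\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Take the family $F_w$ of Lemma \ref{l:def} with $g=g_{t_0}$, and set
\begin{align*}
S(t,w)&=\e e^{3C_1t}(1+A(F_w))^2+\e R(F_w)+Q(F_w),\\
q(t,w)&=\langle F_w,\theta_t\rangle+\int v_t\circ F_w\,d\sigma+S(t,w)-\mu .
\end{align*}
The map $w\mapsto F_w(0)$ is a chart of $X_b$. In this chart $q\geq u$, with equality at $(t_0,0)$. Let $N$ be the matrix of $\theta_{t_0}+dd^cq$ at this point, and put $W=\det(\omega(\xi_i,\bar\xi_j))$. Since $u$ is a subsolution, $h(f(0))$ is finite, $N>0$, and
\[
\partial_tq\leq\log\det N-\log W(0)+h(f(0))\leq\tr N-n-\log W(0)+h(f(0)).
\]
The frame is $g$-orthonormal on the circle, so \eqref{e:boxT} gives
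\[
\tr N=\int\tr_g(\theta_{t_0}+dd^cv)\circ f\,d\sigma+\Box S .
\]
Moreover $dd^c\log W=f^*\kappa$, and $W=\Omega/g^n$ on the circle. Hence
\[
-\log W(0)=\langle f,\kappa\rangle+\int\log\frac{g^n}{\Omega}\circ f\,d\sigma .
\]
On the other hand $\partial_tq=\langle f,\gamma\rangle+\int\partial_tv\circ f\,d\sigma+\partial_tS$. Since $v$ is a supersolution, these relations combine to
\[
\Big[\langle f,\gamma-\kappa\rangle+\int\hat h\circ f\,d\sigma-h(f(0))\Big]+\partial_tS\leq\Box S .
\]
The bracket is nonnegative by \eqref{e:twist} and Jensen's formula. By Lemma \ref{l:area} and (c) we conclude that
\[
3\e C_1e^{3C_1t_0}(1+A)^2=\partial_tS\leq\Box S\leq2\e C_1e^{3C_1t_0}(1+A)^2 ,
\]
which is absurd. \qed

\subsection{The stationary equation}

\begin{cor}\label{c:stat}
Assume \eqref{e:twist}. Let $v$ be a supersolution of \eqref{e:stat} with twist $\hat h$, and let $u$ be an extendable subsolution on $X_b$ with twist $h$. Then $u\leq P_\gamma(v)$ on $X_b$.
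\end{cor}

\begin{proof}
Set
\[
u_t=tu+\int_0^tn\log s\,ds,\qquad v_t=tv+\int_0^t\Big(n\log(1+s)+\frac C{1+s}\Big)ds ,
\]
with $u_0=0$. As $\theta_t\geq t\gamma$, the function $u_t$ is a subsolution of \eqref{e:flow}. For $C$ large, $v_t$ is a supersolution, with metrics $(1+t)g$. If $u\leq\Phi|_{X_b}$ with $\Phi$ a $\gamma$-psh function, then $u_t\leq t\Phi+C_T$ for $t\leq T$. So Theorem \ref{t:main} applies for every $T$. For each $f\in\cD$ it gives, as $t\to\infty$,
\[
t\,u(f(0))\leq\langle f,\omega\rangle+t\langle f,\gamma\rangle+t\int v\circ f\,d\sigma+O(\log t).
\]
Divide by $t$, let $t\to\infty$, and use Theorem \ref{t:pol}.
\end{proof}

\section{Reducing the poles on a fibre}\label{s:poles}

We return to a family over $\Delta$, and assume $\gamma\geq\kappa$. We write $d$ for the distance on $X_0$. The goal of this section is the following.

\begin{prop}\label{p:ext}
Suppose that near $X_0$ there is $\chi$ with analytic singularities, $\gamma+dd^c\chi\geq c\omega$ for some $c>0$, and $\chi_0:=\chi|_{X_0}\not\equiv-\infty$. Then $(1-\delta)\psi+\delta\chi_0$ is extendable, for every $\gamma$-psh function $\psi$ on $X_0$ and every $\delta\in(0,1)$.
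\end{prop}

\subsection{Moving a pole}

\begin{lem}\label{l:key}
For each $\e>0$ there is an integer $k$ with the following property. Let $\Psi$ be quasi-psh on $X_0$ and smooth outside a proper analytic set $Z$, with $\gamma+dd^c\Psi\geq\e\omega$. Let $\Phi$ be $\gamma$-psh with analytic singularities near $X_0$, and finite on $X_0\setminus Z$. Assume that $\Psi-\Phi\to-\infty$ at $Z$, and that
\[
\Psi\leq2\nu\log d(\cdot,Y)^2+C
\]
for some nonempty closed set $Y\subset Z$ and some $\nu\in(0,1]$. Then there is a $\gamma$-psh function $U$ near $X_0$ such that
\[
\Psi\leq U+\frac\nu{k+1}\log d(\cdot,Y)^2+C\qquad\text{on }X_0 .
\]
\end{lem}

\begin{proof}
Fix $r<1$ such that $\Phi$ is defined near $\overline{\X_r}$, and let $U=P_\gamma(0)$ on $\X_r$. Fix $x\in Y$. The constants $C$ below depend neither on $x$ nor on the index $j$.

Take coordinates $z$ on $X_0$ centred at $x$, with range $\{|z|<4\}$, by translating charts of a fixed finite atlas. Let $\zeta$ be a cut-off function equal to $1$ on $\{|z|\leq2\}$ and supported in $\{|z|<3\}$. For $\lambda\in\C^n$ with $|\lambda|<3/2$, put
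\[
L=\zeta\log|z-\lambda|^2+C_2|\lambda|^2 .
\]
For $C_2$ large, $dd^cL\geq-C_2\omega+dd^c|\lambda|^2$ jointly in both variables. Choose $k\geq2(n+1)C_2/\e$. Then
\[
\Gamma=\Psi+\frac{n+\nu}kL
\]
is $\gamma$-psh, and strictly so on the set where it is smooth. We shall apply Corollary \ref{c:stat} to the family $\X\times\C^n\to\Delta\times\C^n$ and the form $(k+1)\gamma$. The base is $B=\{|y|<r\}\times\B$, with $\B$ the unit ball, and $b=(0,0)$.

\smallskip
{\bf Step 1: the twist.} We construct $\gamma$-psh functions $\Gamma_j\leq C$, defined over a neighbourhood of $\overline B$, which equal $\max(\Gamma,\Phi-j)$ on $\{y=0\}$.

We work over $|\lambda|\leq5/4$. Take $C_3\geq2$ with $\Gamma\leq\Phi+C_3-2$ on $\{y=0\}$. Outside $Z$, the set $\{\Gamma\geq\Phi-j-1\}$ is a compact subset of the smooth locus of $\Gamma$. Let $O$ be a relatively compact neighbourhood of it in that locus. Using a smooth trivialization of $\pi$, define $\tilde\Gamma=\Gamma+K_j|y|^2$ on $O\times\{|y|<\rho\}$. For $K_j$ large and then $\rho$ small, $\tilde\Gamma$ is $\gamma$-psh and $\tilde\Gamma\leq\Phi+C_3-1$. Moreover $\tilde\Gamma<\Phi-j$ near $\partial O\times\{|y|<\rho\}$. Choose $\delta>0$ with $\delta\log(\rho^2/4)\geq-1$, and set
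\[
\Gamma_j=\max\big(\tilde\Gamma,\ \Phi-j,\ \Phi+C_3+\delta\log|y|^2\big),
\]
omitting $\tilde\Gamma$ where it is not defined. This function has the required properties.

The twist $h_j=k\Gamma_j$ satisfies \eqref{e:twist}, because
\[
(k+1)\gamma-\kappa+dd^ch_j=k(\gamma+dd^c\Gamma_j)+(\gamma-\kappa)\geq0 .
\]
Choose smooth $\hat h_j$ with $h_j\leq\hat h_j\leq C$ and $\hat h_j\to k\Gamma$ almost everywhere on $X_0\times\B$.

\smallskip
{\bf Step 2: the supersolution.} Let $\omega_1$ be a multiple of $\omega$ with $\omega_1\geq(k+1)\gamma$ near $\overline{\X_r}$. By the Aubin-Yau theorem \cite{Yau78} we can solve
\[
(\omega_1+dd^cv_j)^n=e^{v_j-\hat h_j}\Omega
\]
on each fibre. The solution depends smoothly on $(y,\lambda)$, by the implicit function theorem. It is a supersolution by (S1). On each fibre $\int e^{v_j-\hat h_j}\Omega=\int\omega_1^n$, so $v_j\leq C$ by \eqref{e:sup}. Hence $\phi_j=P_{(k+1)\gamma}(v_j)$ satisfies
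\begin{equation}\label{e:phij}
\phi_j\leq(k+1)U+C,\qquad\int_{X_0\times\B}e^{\phi_j-\hat h_j}\leq C .
\end{equation}

\smallskip
{\bf Step 3: the subsolution.} On $X_0$ put $u=(k+1)\Psi+\eta\zeta|z|^{2\nu/n}-C_4$, with $\eta>0$ small. Outside $Z$ we have
\[
((k+1)\gamma+dd^cu)^n\geq C^{-1}d(\cdot,x)^{2\nu-2n}\,\Omega .
\]
On the other hand, at $(y,\lambda)=(0,0)$ we have $h_j\geq k\Gamma$, so
\[
e^{u-h_j}\leq Ce^{-C_4}e^{\Psi}d(\cdot,x)^{-2(n+\nu)}\leq Ce^{-C_4}d(\cdot,x)^{2\nu-2n}.
\]
Since $u=-\infty$ on $Z$, it is a subsolution for every $j$ once $C_4$ is large. It is extendable, as $u\leq(k+1)\Phi+C$. Corollary \ref{c:stat} gives
\begin{equation}\label{e:centre}
\phi_j(\cdot,0)\geq(k+1)\Psi-C\qquad\text{on }X_0 .
\end{equation}

\smallskip
{\bf Step 4: the Schwarz lemma.} By \eqref{e:phij} and \eqref{e:centre}, a subsequence of $\phi_j|_{X_0\times\B}$ converges in $L^1_{loc}$ and almost everywhere to a $(k+1)\gamma$-psh function $\phi$. This limit satisfies $\phi\leq(k+1)U+C$. It satisfies \eqref{e:centre}, since $\phi\geq\limsup\phi_j$ everywhere. By Fatou's lemma, $e^{\phi-k\Gamma}$ is integrable.

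For almost every $x'$ with $|z(x')|<1/2$ we therefore have
\[
\int_\B e^{\phi(x',\lambda)}|z(x')-\lambda|^{-2(n+\nu)}d\lambda<\infty .
\]
By Jensen's inequality on spheres, the psh function $\phi(x',\cdot)$ has Lelong number at least $\nu$ at $\lambda=z(x')$, the Lelong number of $\log|\lambda|^2$ being normalized to $1$. Apply the Schwarz lemma on the ball of radius $1/2$ about this point, and evaluate at $\lambda=0$:
\[
(k+1)\Psi(x')-C\leq\phi(x',0)\leq(k+1)U(x')+\nu\log|z(x')|^2+C .
\]
By upper semicontinuity of $U$, the resulting bound for $\Psi$ holds at every $x'\notin Z$ with $|z(x')|<1/2$. Elsewhere we use $\Psi\leq\Phi+C\leq U+C$. Thus $\Psi\leq U+\frac\nu{k+1}\log d(\cdot,x)^2+C$ on $X_0$. Taking the infimum over $x\in Y$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{p:ext}}
If $(1-\delta_1)^2=1-\delta$, then
\[
(1-\delta)\psi+\delta\chi_0=(1-\delta_1)\big[(1-\delta_1)\psi+\delta_1\chi_0\big]+\delta_1\chi_0 .
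\]
Applying Theorem \ref{t:dem} to the bracket, we may assume that $\psi$ has analytic singularities. We may also assume that $\psi,\chi_0\leq0$, and that both $\gamma+dd^c\psi$ and $\gamma+dd^c\chi_0$ dominate $2\e\omega$ for some $\e>0$. Let $k$ be given by Lemma \ref{l:key}.

Let $Y$ be the polar set of $\chi_0$, and let $Z$ be that of $\psi+\chi_0$. If $Y$ is empty there is nothing to prove. Otherwise put $\ell=\log d(\cdot,Y)^2$. By the inequality of \L ojasiewicz there is $a\in(0,1]$ with
\[
\chi_0\leq a\ell+C,\qquad\ell\leq a\chi_0+C .
\]
Write $\Psi_\delta=(1-\delta)\psi+\delta\chi_0$. The function $\Psi_1$ is extendable, and the set of $\delta$ for which $\Psi_\delta$ is extendable is an interval. So it suffices to pass from $\delta$ to
\[
\delta'=\delta\Big(1-\frac{a^2}{4(k+1)}\Big).
\]

Let $\Psi_\delta\leq\Phi_1|_{X_0}$ with $\Phi_1$ a $\gamma$-psh function near $X_0$, and let $s>0$ be small. By Theorem \ref{t:dem} there is a $\gamma$-psh function $\Phi\geq(1-s)\Phi_1+s\chi$ with analytic singularities near $X_0$. Set
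\[
\Psi=(1-s)\Psi_\delta+s\chi_0+s(\psi+\chi_0)=(1-\delta+s\delta)\psi+(\delta+2s-s\delta)\chi_0 .
\]
For $s$ small we have $\gamma+dd^c\Psi\geq\e\omega$. Also $\Psi-\Phi\leq s(\psi+\chi_0)$, which tends to $-\infty$ at $Z$, and $\Psi\leq a\delta\ell+C$. Lemma \ref{l:key} with $\nu=a\delta/2$ gives
\[
\Psi-\frac{a^2\delta}{2(k+1)}\chi_0\leq U+C\qquad\text{on }X_0\setminus Z.
\]
For $s$ small, the coefficients of $\psi$ and $\chi_0$ on the left are at most $1-\delta'$ and $\delta'$ respectively. Both functions are nonpositive, so $\Psi_{\delta'}\leq U+C$. \qed

\section{Proof of Theorems A and B}\label{s:proof}

\subsection{K\"ahler currents on the total space}

\begin{lem}\label{l:generic}
There is a null set $\mathcal N\subset\Delta$ with the following property. Let $y\notin\mathcal N$, and let $\alpha$ be a smooth closed real $(1,1)$-form on $\X$ which is big on $X_y$. Then near $X_y$ there is an $\alpha$-psh function which is not identically $-\infty$ on $X_y$.
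\end{lem}

\begin{proof}
By a configuration on $X_y$ we mean a finite sequence of blow-ups along smooth centres $p:Y\to X_y$, together with finitely many smooth divisors $D_i\subset Y$. The Douady space of a second countable complex space is second countable \cite{Fuj79}. Stratify the locus of smooth submanifolds of the fibres into countably many manifolds, blow up the universal submanifolds, and iterate. We obtain countably many second countable complex manifolds $S_j$, with holomorphic maps $S_j\to\Delta$ and smooth families of configurations over them. Every configuration occurs in one of these families.

Let $\mathcal N$ be the union of the critical values of the maps $S_j\to\Delta$. It is null by Sard's theorem. For $y\notin\mathcal N$ these maps have local sections through every point above $y$. So every configuration on $X_y$ extends over a neighbourhood of $y$.

Since $\alpha$ is big on $X_y$, there are a configuration and numbers $a_i\geq0$ such that $p^*\{\alpha\}-\sum a_i\{D_i\}$ is K\"ahler on $Y$ \cite[Section 3]{DP04}. Extend the configuration. Let $s_i$ be sections cutting out the extended divisors, and let $\Theta_i$ be the curvatures of smooth metrics on their line bundles. The form $p^*\alpha-\sum a_i\Theta_i+dd^c\rho$ is positive on $Y$ for some smooth $\rho$. Extend $\rho$ smoothly and add $C|\pi\circ p-y|^2$; the form is then positive near $Y$. The function $\rho+\sum a_i\log|s_i|^2$ is $p^*\alpha$-psh near $Y$, and it descends to the required function.
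\end{proof}

\begin{prop}\label{p:big}
Assume that $\gamma\geq\kappa+\e\omega$ for some $\e>0$, and that $\gamma$ is big on the fibres over a nonempty open set. Then for each $r<1$ there is $\chi\leq0$ on $\X_r$ with analytic singularities, not identically $-\infty$ on any fibre, such that $\gamma+dd^c\chi\geq c\omega$ for some $c>0$. In particular $\gamma$ is big on every fibre.
\end{prop}

\begin{proof}
Pick $y\notin\mathcal N$ in the open set, and $\eta\in(0,\e)$ such that $\gamma-2\eta\omega$ is big on $X_y$. Lemma \ref{l:generic} gives a $(\gamma-2\eta\omega)$-psh function $\Phi$ near $X_y$. By (S2), $\Phi|_{X_y}-C$ is an extendable subsolution of \eqref{e:stat} for the form $\gamma-\eta\omega\geq\kappa$, with $h=0$. A large constant is a supersolution, with $g=\omega$. By Corollary \ref{c:stat} there is a $(\gamma-\eta\omega)$-psh function on $\X_{r'}$, for any $r'\in(|y|,1)$.

Regularize it by Theorem \ref{t:dem}. On a smaller disc the polar set contains finitely many fibres $X_{y_i}$. Remove them by subtracting suitable multiples of $\log|\pi-y_i|^2$, and regularize once more.
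\end{proof}

\subsection{Variation of the stationary solutions}

\begin{prop}\label{p:psh}
Under the assumptions of Proposition \ref{p:big}, let $\phi_y$ be the unique $\gamma$-psh function of full mass on $X_y$ such that $(\gamma+dd^c\phi_y)^n=e^{\phi_y}\Omega$ \cite[Theorem 6.1]{BEGZ10}. Then the $\phi_y$ are the restrictions of a $\gamma$-psh function $\phi$ on $\X$, and $\vol(X_y,\gamma)$ does not depend on $y$.
\end{prop}

\begin{proof}
Fix $r<1$. Take $\chi$ as in Proposition \ref{p:big} over a slightly larger disc, and let $Z$ be its polar set. Let $\Xi$ be smooth, convex and nondecreasing, constant on $(-\infty,-1]$ and equal to the identity on $[1,\infty)$. Choose $C_5>0$ with $\gamma+C_5\omega\geq c\omega$ over that disc, and set
\[
\chi_j=\Xi(\chi+j)-j,\qquad\mu_j=C_5\big(1-\Xi'(\chi+j)\big).
\]
These functions are smooth. The $\mu_j\geq0$ decrease with $j$ and vanish on $\{\chi\geq1-j\}$. Moreover
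\begin{equation}\label{e:herm}
\gamma+\mu_j\omega+dd^c\chi_j\geq c\omega .
\end{equation}
By Cherrier's theorem \cite{Che87}, on each fibre the hermitian Monge-Amp\`ere equation
\[
(\gamma+\mu_j\omega+dd^cv_j)^n=e^{v_j}\Omega
\]
has a unique smooth solution. It depends smoothly on $y$. By (S1), $v_j$ is a supersolution and dominates all subsolutions. By the maximum principle it decreases with $j$.

We first identify the limit. Fix $C$ such that $\chi-C$ is a subsolution, so that $v_j\geq\chi-C$. On $X_y\setminus Z$ the limit is then locally bounded and $\gamma$-psh. It solves \eqref{e:stat} there, by Bedford-Taylor continuity. Being bounded above, it extends to a $\gamma$-psh function on $X_y$. By (S2) it dominates $(1-\delta)V_\gamma+\delta\chi-C_\delta$ for all $\delta\in(0,1)$, so it has full mass by Theorem \ref{t:vol}(2). Hence it equals $\phi_y$. In particular
\[
\vol(X_y,\gamma)=\inf_j\int_{X_y}e^{v_j}\Omega
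\]
is upper semicontinuous in $y$.

By (S3) and (S4), $u=(1-\delta)\phi_y+\delta(\chi-C)$ is a subsolution on $X_y$; note that $u=-\infty$ on $Z$. It is extendable by Proposition \ref{p:ext}, applied at the fibre $X_y$. Corollary \ref{c:stat} gives $u\leq P_\gamma(v_j)\leq v_j$ on $X_y$. Let $\delta\to0$ and then $j\to\infty$. The decreasing limit $\phi$ of the $P_\gamma(v_j)$ is $\gamma$-psh on $\X_r$. It equals $\phi_y$ on $X_y\setminus Z$, hence on all of $X_y$. As $r$ is arbitrary, the first assertion follows.

For the volume, Theorem \ref{t:dem} gives a $\gamma$-psh function $\Phi'\geq(1-\delta)\phi+\delta\chi$ with analytic singularities near $\overline{\X_r}$. Let $m(y)$ be the mass of $\Phi'|_{X_y}$. By Theorem \ref{t:vol}(2),
\[
(1-\delta)^n\vol(X_y,\gamma)\leq m(y)\leq\vol(X_y,\gamma).
\]
The function $m$ is the fibre integral of a smooth positive form on the complement of the polar set, so it is lower semicontinuous. On a log resolution of $\Phi'$ it is an intersection number for all but finitely many $y$. So it equals a constant $m_0$ outside a finite set, and $m\leq m_0$ everywhere. With the upper semicontinuity of the volume, we get
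\[
(1-\delta)^n\vol(X_y,\gamma)\leq m_0\leq\vol(X_{y'},\gamma)\qquad\text{for all }|y|,|y'|<r.
\]
Letting $\delta\to0$ shows that the volume is constant.
\end{proof}

Since the volume is constant, the function $\Phi_\gamma=\phi-\log\vol(X_0,\gamma)$ is $\gamma$-psh on $\X$ and satisfies $\int_{X_y}e^{\Phi_\gamma}\Omega=1$ for all $y$. Suppose that $\gamma\leq C_0\omega$ on $\X_r$. Then \eqref{e:sup} and Theorem \ref{t:vol}(3) give
\begin{equation}\label{e:unif}
\Phi_\gamma\leq C\ \text{ on }\X_r,\qquad\Phi_\gamma\geq V_{\gamma|_{X_y}}-C_y\ \text{ on }X_y\quad(|y|<r).
\end{equation}
The constants depend on $\gamma$ only through $C_0$.

\subsection{Proof of Theorem A}
Let $\gamma=\kappa+\beta$ be pseudoeffective on $X_0$, and put $\gamma_\e=\gamma+\e\omega$. Let $\e^*$ be the infimum of those $\e>0$ for which $\gamma_\e$ is big on all fibres. For $\e$ large, $\gamma_\e$ is K\"ahler near $X_0$. So $\e^*<\infty$ by Proposition \ref{p:big}.

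Suppose $\e^*>0$. For $\e>\e^*$ and every $y$, Proposition \ref{p:psh} gives
\[
\vol(X_y,\gamma_\e)=\vol(X_0,\gamma_\e)\geq\e^n\int_{X_0}\omega^n .
\]
By continuity of the volume, $\gamma_{\e^*}$ is big on every fibre. Proposition \ref{p:big} with $r=1/2$ then shows that $\gamma_\e$ is big on the fibres over $\{|y|<1/2\}$, for some $\e\in(0,\e^*)$. By the same proposition it is big on all fibres, a contradiction. Thus $\e^*=0$.

It follows that $\gamma$ is pseudoeffective on every fibre. Its volume is constant, by continuity. By \eqref{e:unif}, the functions $\Phi_{\gamma_\e}$ with $0<\e\leq1$ are locally uniformly bounded above. On each fibre they satisfy
\[
\Phi_{\gamma_\e}\geq V_{\gamma_\e|_{X_y}}-C_y\geq V_{\gamma|_{X_y}}-C_y .
\]
Along a sequence $\e\to0$ they therefore converge in $L^1_{loc}(\X)$ to a $\gamma$-psh function $\Phi$. Since $\Phi\geq\limsup\Phi_{\gamma_\e}$ at every point, $\Phi$ has minimal singularities on every fibre. \qed

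\subsection{Proof of Theorem B}
We use the K\"ahler version of the Ohsawa-Takegoshi theorem \cite[Theorem 1.1]{Cao17}. It says the following. Let $L'$ be a line bundle on $\X$ with a singular metric of semipositive curvature, not identically infinite on $X_0$. Then every section of $K_{X_0}+L'$ which is square integrable for this metric extends to a section of $K_\X+L'$.

Let $s\neq0$ be a section of $mK_{X_0}+L$. Let $m\beta$ be the curvature of $L$, and put $\gamma=\kappa+\beta$. The function $\frac1m\log|s|^2$ is $\gamma$-psh on $X_0$. Theorem A gives a $\gamma$-psh function $\Phi$ on $\X$ with $|s|^{2/m}\leq Ce^{\Phi}$ on $X_0$. Multiply the smooth metric of $L'=(m-1)K_{\X/\Delta}+L$ by $e^{-(m-1)\Phi}$. The new curvature is $(m-1)(\gamma+dd^c\Phi)+\beta\geq0$, and
\[
\int_{X_0}|s|^2e^{-(m-1)\Phi}\,\Omega\leq C\int_{X_0}|s|^{2/m}\,\Omega<\infty .
\]
So $s$ extends to $\X$. The same holds at every fibre, so $y\mapsto h^0(X_y,mK_{X_y}+L)$ is lower semicontinuous. It is also upper semicontinuous, by Grauert's theorem, and is therefore constant. \qed

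\section{Running the flow past the singular times}\label{s:flow}

\begin{proof}[Proof of Theorem C]
Note that $\theta_t=t\gamma_{1/t}$. The class of $\gamma_\e$ is big on $X_0$ for some $\e\in(0,1/T)$. Theorem A, applied with $\beta+\e\omega$, shows that $\gamma_{1/t}$ is big on all fibres for $0<t\leq T$.

Fix $r<1$. Take $\chi,Z,\chi_j,\mu_j$ as in the proof of Proposition \ref{p:psh}, for the form $\gamma_{1/T}$. By \eqref{e:herm}, the forms $\theta_t+t\mu_j\omega+t\,dd^c\chi_j$ are positive for $t\in[0,T]$. The hermitian flow
\[
\partial_tv_j=\log\frac{(\theta_t+t\mu_j\omega+dd^cv_j)^n}{\Omega},\qquad v_j|_{t=0}=0,
\]
therefore has a smooth solution on $[0,T]$ on each fibre \cite{TW15,To18}. It depends smoothly on $y$. By (S1) these are supersolutions, and they dominate all subsolutions. They decrease to a function $v_\infty\geq t\chi-Ct$, where $C$ is chosen so that $t\chi-Ct$ is a subsolution.

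Fix a fibre $X_y$ with $|y|<r$. By (S3) and (S4),
\[
u^\delta_t=(1-\delta)v_{\infty,t}+\delta(t\chi-Ct)
\]
is a subsolution on $X_y$; it equals $-\infty$ on $Z$ for $t>0$. Letting $\delta\to0$, we see that the weak solution equals $v_\infty$ outside $Z$.

Outside $Z$, the function $v_{\infty,t}$ is $\theta_t$-psh on $X_y$, and it is uniformly bounded above. Hence $u_t^\delta\leq V_{\theta_t|_{X_y}}+C$. Choose $t_1>0$ with $\theta_t>0$ on $\X_r$ for $t\leq t_1$. For such $t$ we take $\Phi_t=C$. For $t\in[t_1,T]$ we take $\Phi_t=t\Phi_{\gamma_{1/t}}+C$ and use \eqref{e:unif}. The hypothesis of Theorem \ref{t:main} is thus satisfied, and
\[
u^\delta_t\leq P_{\theta_t}(v_{j,t})\leq v_{j,t}\qquad\text{on }X_y .
\]
Let $\delta\to0$ and $j\to\infty$. The decreasing limit of the $P_{\theta_t}(v_{j,t})$ is $\theta_t$-psh on $\X_r$, and on each fibre it equals the weak solution outside $Z$. Its restriction to a fibre is quasi-psh, hence determined by its values almost everywhere. So these functions agree for different $r$, and they define the required function on $\X$.
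\end{proof}

\begin{thebibliography}{BEGZ10}

\bibitem[AS95]{AS95} U. Angehrn, Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem[Ber13]{Ber13} R. Berman, \emph{Relative K\"ahler-Ricci flows and their quantization}, Anal. PDE 6 (2013).

\bibitem[Bou02]{Bou02} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).

\bibitem[BEGZ10]{BEGZ10} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).

\bibitem[Cao17]{Cao17} J. Cao, \emph{Ohsawa-Takegoshi extension theorem for compact K\"ahler manifolds and applications}, in: Complex and symplectic geometry, Springer INdAM Ser. 21 (2017).

\bibitem[CP20]{CP20} J. Cao, M. P\u aun, \emph{On extension of pluricanonical forms defined on the central fiber of a K\"ahler family}, arXiv:2012.05063.

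\bibitem[Che87]{Che87} P. Cherrier, \emph{\'Equations de Monge-Amp\`ere sur les vari\'et\'es hermitiennes compactes}, Bull. Sci. Math. 111 (1987).

\bibitem[CG81]{CG81} K. Clancey, I. Gohberg, \emph{Factorization of matrix functions and singular integral operators}, Birkh\"auser, 1981.

\bibitem[CS93]{CS93} R. Coifman, S. Semmes, \emph{Interpolation of Banach spaces, Perron processes, and Yang-Mills}, Amer. J. Math. 115 (1993).

\bibitem[CGZ13]{CGZ13} D. Coman, V. Guedj, A. Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013).

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[Dem22]{Dem22} J.-P. Demailly, \emph{Bergman bundles and applications to the geometry of compact complex manifolds}, Pure Appl. Math. Q. 18 (2022).

\bibitem[DP04]{DP04} J.-P. Demailly, M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

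\bibitem[DGG23]{DGG23} E. Di Nezza, V. Guedj, H. Guenancia, \emph{Families of K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023).

\bibitem[DNL17]{DNL17} E. Di Nezza, C. H. Lu, \emph{Uniqueness and short time regularity of the weak K\"ahler-Ricci flow}, Adv. Math. 305 (2017).

\bibitem[DX26]{DX26} Y.-H. Du, S.-Y. Xie, \emph{Analytic construction of rational curves in Fano manifolds}, preprint (2026).

\bibitem[EGZ16]{EGZ16} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Weak solutions to degenerate complex Monge-Amp\`ere flows II}, Adv. Math. 293 (2016).

\bibitem[Fuj79]{Fuj79} A. Fujiki, \emph{Countability of the Douady space of a complex space}, Japan. J. Math. 5 (1979).

\bibitem[GZ17]{GZ17} V. Guedj, A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 729 (2017).

\bibitem[HLR26]{HLR26} C. Hacon, Y. Li, S. Rao, \emph{On pseudo-effectivity and volumes of adjoint classes in K\"ahler families with projective central fiber}, preprint (2026).

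\bibitem[Iwa26]{Iwa26} M. Iwai, \emph{An exposition of Kobayashi's canonical ampleness conjecture}, arXiv:2611.35597.

\bibitem[Lev83]{Lev83} M. Levine, \emph{Pluri-canonical divisors on K\"ahler manifolds}, Invent. Math. 74 (1983).

\bibitem[Mag12]{Mag12} B. S. Magn\'usson, \emph{Extremal $\omega$-plurisubharmonic functions as envelopes of disc functionals: generalization and applications to the local theory}, Math. Scand. 111 (2012).

\bibitem[MS12]{MS12} D. McDuff, D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Nak87]{Nak87} N. Nakayama, \emph{The lower semi-continuity of the plurigenera of complex varieties}, Adv. Stud. Pure Math. 10 (1987).

\bibitem[OAI26]{OAI26} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint (2026), github.com/openai/math.

\bibitem[Pau07]{Pau07} M. P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. 76 (2007).

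\bibitem[Pau17]{Pau17} M. P\u aun, \emph{Relative adjoint transcendental classes and Albanese map of compact K\"ahler manifolds with nef Ricci curvature}, Adv. Stud. Pure Math. 74 (2017).

\bibitem[Sch12]{Sch12} G. Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. 190 (2012).

\bibitem[Siu98]{Siu98} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998).

\bibitem[Siu02]{Siu02} Y.-T. Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, in: Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[ST17]{ST17} J. Song, G. Tian, \emph{The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017).

\bibitem[To17]{To17} T. D. T\^o, \emph{Regularizing properties of complex Monge-Amp\`ere flows}, J. Funct. Anal. 272 (2017).

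\bibitem[To18]{To18} T. D. T\^o, \emph{Regularizing properties of complex Monge-Amp\`ere flows II: Hermitian manifolds}, Math. Ann. 372 (2018).

\bibitem[To21]{To21} T. D. T\^o, \emph{Convergence of the weak K\"ahler-Ricci flow on manifolds of general type}, Int. Math. Res. Not. (2021).

\bibitem[TW15]{TW15} V. Tosatti, B. Weinkove, \emph{On the evolution of a Hermitian metric by its Chern-Ricci form}, J. Differential Geom. 99 (2015).

\bibitem[Tsu09]{Tsu09} H. Tsuji, \emph{Ricci iterations and canonical K\"ahler-Einstein currents on log canonical pairs}, arXiv:0903.5445.

\bibitem[WN19]{WN19} D. Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge-Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019).

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

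\end{document}
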